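# Well-posedness of dispersive equations of every order on the line, and failure of the Takeuchi–Mizohata condition in higher dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterize $L^2$ and $H^\infty$ well-posedness for $p$-evolution equations on the line, for every $p\ge2$. All coefficients may depend on $t$ and $x$, and no decay is assumed. The criterion is a one-sided bound for an explicit integral along rays. We also prove that $L^2$ well-posedness by itself implies the full Kato smoothing effect. In every dimension $d\ge2$, we construct a Schrödinger operator that satisfies the Takeuchi–Mizohata condition and is ill-posed with any finite loss of derivatives.

## 1. Introduction

Let $p\ge2$, $D=-i\partial$, and
$$P=D_t+L,\qquad L=\sum_{j=0}^p a_j(t,x)D_x^j,\qquad (t,x)\in\mathbb R^2. \tag{1.1}$$
The $a_j$ are complex valued and belong to $\mathcal B^\infty(\mathbb R^2)$, the space of functions bounded with all derivatives. We assume that $a_p$ is real and $\inf a_p>0$.

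Let $\mathcal I$ be an open time interval. We call $P$ **$H^\infty$ well-posed** on $\mathcal I$ if the following two properties hold for every compact interval $J=[s,s']\subset\mathcal I$.

First, for $u_0\in H^\infty$ and $f\in C(J;H^\infty)$, the problem $Pu=f$, $u(s)=u_0$ has a unique solution in $C^1(J;H^\infty)$. Second, there are $C$ and an integer $m_*\ge0$ such that
$$\|u(t_2)\|_{L^2}\le C\Big(\|u(t_1)\|_{H^{m_*}}+\int_{t_1}^{t_2}\|Pu(t)\|_{H^{m_*}}\,dt\Big) \tag{1.2}$$
for all $u\in C^1(J;H^\infty)$ and $t_1\le t_2$ in $J$. If one can always take $m_*=0$, we call $P$ **$L^2$ well-posed**.

### 1.1. Previous results

**Second order.** For $D_t-\Delta+a(x)\cdot D+c(x)$ on $\mathbb R^d$, Mizohata [14] proved that $L^2$ well-posedness requires
$$\Big|\int_\gamma \operatorname{Im}a\cdot dx\Big|\le C\quad\text{for all line segments }\gamma. \tag{M}$$
Ichinose [10] proved that $H^\infty$ well-posedness requires the same bound with $C\log(2+|\gamma|)$ on the right. Both conditions are sufficient when $d=1$. Takeuchi [16] claimed that (M) is sufficient in every dimension, but his argument had an error [14].

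This question led to the Mizohata–Takeuchi conjecture, which Cairo disproved [6]; see also [5]. Those counterexamples concern a weighted inequality for free waves. I know of no earlier counterexample for the Cauchy problem itself.

**Higher order, time-independent coefficients, $a_p=1$.** Well-posedness in $L^2$ in both time directions was characterized for $p=3,4$ by Tarama [17, 18] and Mizuhara [15], and for $p=5,6$ by Kim [12]. For larger $p$, Tarama [18] found necessary conditions whose sufficiency, to my knowledge, has remained open.

**Time-dependent coefficients.** Akhunov [1] found a sharp condition for equations of KdV type. For general $p$ and $a_p=a_p(t)$, Ascanelli, Boiti and Zanghirati gave sufficient decay conditions [3] and a necessary condition on $\operatorname{Im}a_{p-1}$ [4]. Smoothing estimates of arbitrary order were proved under decay assumptions by Chihara [7] and by Arias Junior, Ascanelli and Cappiello [2]. The papers [2, 3, 4] allow coefficients that are only continuous in time. We use smoothness in time.

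### 1.2. New results

The equation
$$\sum_{j=0}^p a_j\,(D_x+k)^j1=\zeta^p \tag{1.3}$$
has a unique formal solution $a_p^{-1/p}\zeta+\sum_{j\ge0}k_j(t,x)\zeta^{-j}$. Indeed, comparing powers of $\zeta$ gives each $k_j$ as a polynomial in $a_p^{\pm1/p}$, the coefficients, and their $x$-derivatives. From now on,
$$k(t,x,\zeta)=a_p^{-1/p}\zeta+\sum_{j=0}^{p-2}k_j(t,x)\zeta^{-j}.$$
This finite sum solves (1.3) up to $O(1)$.

Fix a large $\zeta_0$. A **ray segment** $\gamma$ is a solution, on a compact time interval and with $|\zeta|\ge\zeta_0$, of
$$\dot x=\frac{p\zeta^{p-1}}{\partial_\zeta\operatorname{Re}k},\qquad \dot\zeta=-\frac{\partial_t\operatorname{Re}k}{\partial_\zeta\operatorname{Re}k}.$$
Its frequency $\lambda(\gamma)$ is the initial value of $|\zeta|$. Over bounded times, $|\zeta|\simeq\lambda(\gamma)$ and $|\dot x|\simeq\lambda(\gamma)^{p-1}$. Its **gain** is
$$G(\gamma)=-\int_\gamma\operatorname{Im}k\,dx,$$
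where $\gamma$ is oriented by increasing time.

**Theorem 1.** *Let $P$ be as in (1.1).*

*(a) $P$ is $L^2$ well-posed on $\mathcal I$ if and only if, for each compact $J\subset\mathcal I$, all ray segments over $J$ satisfy $G(\gamma)\le C_J$.*

*(b) $P$ is $H^\infty$ well-posed on $\mathcal I$ if and only if, for each compact $J\subset\mathcal I$, they satisfy $G(\gamma)\le C_J\log\lambda(\gamma)$.*

**Theorem 2.** *Suppose $P$ is $L^2$ well-posed on $\mathcal I$. Let $J=[s,s']\subset\mathcal I$, $m\in\mathbb R$, $\nu>1/2$ and $0\le\theta<1$. Whenever the right side below is finite, $Pu=f_1+f_2$, $u(s)=u_0$ has a unique solution $u\in C(J;H^m)$, and*
$$\begin{aligned}
&\|u\|_{L^\infty H^m}+\|\langle x\rangle^{-\nu}\langle D_x\rangle^{m+\frac{p-1}2}u\|_{L^2(J\times\mathbb R)}+\|\langle x\rangle^{-\frac\theta2}\langle D_x\rangle^{m+\theta\frac{p-1}2}u\|_{L^2(J\times\mathbb R)}\\
&\qquad\le C\Big(\|u_0\|_{H^m}+\|f_1\|_{L^1H^m}+\|\langle x\rangle^{\nu}\langle D_x\rangle^{m-\frac{p-1}2}f_2\|_{L^2(J\times\mathbb R)}\Big).
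\end{aligned}$$

With $\theta=(p-j)/(p-1)$, these are the estimates of [2, Theorem 1.1]. For the class (1.1), they therefore hold exactly when the problem is $L^2$ well-posed.

**Corollary 3.** *Suppose the coefficients are independent of $t$. Then $P$ is $L^2$ well-posed in both time directions if and only if*
$$\Big|\int_x^{x'}\operatorname{Im}k_j\Big|\le C\langle x-x'\rangle^{j/(p-1)}\qquad(0\le j\le p-2,\ \ x,x'\in\mathbb R).$$
*It is $H^\infty$ well-posed in both directions if and only if this holds with an extra factor $\log(2+|x-x'|)$.*

If $a_p=1$ and $a_{p-1}=0$, then $k_0=0$ and, modulo exact derivatives,
$$-pk_1=a_{p-2},\qquad -pk_2=a_{p-3},\qquad -pk_3=a_{p-4}-\tfrac{p-3}{2p}a_{p-2}^2 .$$
These are the expressions found in [12, 18].

**Theorem 4.** *For every $d\ge2$ there is a real $b\in\mathcal B^\infty(\mathbb R^d)$, tending to zero at infinity with all derivatives, such that*
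$$\Big|\int_\gamma b\,dx_1\Big|\le1\quad\text{for every line segment }\gamma,$$
*while $P=D_t-\Delta+ib(x)D_{x_1}$ violates (1.2) for every $m_*$ on every time interval.*

Thus neither Mizohata's nor Ichinose's condition is sufficient when $d\ge2$.

### 1.3. Method

At frequency $\lambda$, the non-self-adjoint part of $L$ has size $\lambda^{p-1}$, while each step of the calculus in $(x,D_x)$ gains only $\lambda^{-1}$. We use $x$ as the evolution variable. Each step of the calculus in $(t,D_t)$ then gains $\lambda^{-p}$. Section 3 bounds this evolution by the gain, and Sections 4 and 5 return to the Cauchy problem.

Several ingredients have antecedents.

- Exchanging $t$ and $x$ underlies the sharp smoothing estimate in [11].
- Section 3 combines Wick quantization [13] with the refinement argument of the noncommutative sewing lemma [9], used here at its critical exponent.
- An induction on length scales appears in the necessity proofs of [12, 18], and the selection of a segment with nonnegative partial gains appears in [4].
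- Theorem 4 uses many frequencies on the characteristic surface, as does [6].

## 2. Semiclassical set-up

It suffices to analyze $\zeta>0$. For even $p$, the reflection $x\mapsto-x$ replaces $k$ by $-k(t,-x,-\zeta)$. For odd $p$, complex conjugation replaces $k$ by $-\overline{k(t,x,-\zeta)}$. Each operation preserves the class (1.1), maps rays to rays with the same gain, and reverses the sign of the frequency.

### Scaling and symbols

Let $\lambda$ be large and $1\le N\le\lambda^{p-1}$. Put
$$\varepsilon=1/\lambda,\qquad h=\varepsilon/N,\qquad\text{so that }\ \varepsilon^p\le h\le\varepsilon .$$
Write the original variables as $(t_0+N\lambda^{1-p}t,\ x_0+Ny)$. Then
$$\varepsilon^pP=hD_t+\sum_j\varepsilon^{p-j}a_j(hD_y)^j .$$
All estimates are uniform in $\lambda,N,t_0,x_0$.

Let $S$ be the class of symbols $a(t,y,\sigma,\eta)$ with
$$|\partial_y^j\partial_{t,\sigma,\eta}^\alpha a|\le C_{j\alpha}N^j,$$
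and let $\operatorname{Op}(a)=a(t,y,hD_t,hD_y)$. In the variables $(t,Ny)$ this is the usual calculus of bounded symbols, with parameters $h$ and $\varepsilon$ [19, Chapters 4 and 8]. We use the following facts.

- The operators are bounded on $L^2$.
- The composition symbol $a\#b$ has a local asymptotic expansion starting with $ab$. Its $j$th term lies in $\varepsilon^jS$, and in $h^jS$ if both symbols are independent of $\eta$.
- If $|a|\ge c$, then $a$ has an inverse in $S$ for the product $\#$.

The same expansions hold for polynomially growing symbols on bounded sets of $(\sigma,\eta)$. We write $a\equiv b$ on a set if all derivatives of $a-b$ are $O(\varepsilon^\infty)$ there. For operators, $\equiv$ means that the difference has $L^2$ operator norm $O(\varepsilon^\infty)$.

### Model symbols

A **model symbol** is a function $\kappa(t,y,\sigma)$ such that, with $\kappa_0=\operatorname{Re}\kappa$,
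$$\kappa+\sigma\in S,\qquad \operatorname{Im}\kappa\in\varepsilon S,\qquad -\partial_\sigma\kappa_0\ge c>0 .$$
Its rays, and their gains over a $y$-interval $I$, are defined by
$$\frac{dt}{dy}=-\partial_\sigma\kappa_0,\qquad\frac{d\sigma}{dy}=\partial_t\kappa_0,\qquad G_I=-\frac1h\int_I\operatorname{Im}\kappa\,dy .$$
Gronwall's inequality gives the following.

**Stability.** Changing $\kappa$ by an element of $hS$ changes rays by $O(h)$, and gains by $O(1)$, on intervals of length at most one.

For $-\sigma$ in a compact subinterval of $(0,\infty)$, let $\kappa^\flat$ be $\varepsilon k$ evaluated at $\zeta=\lambda(-\sigma)^{1/p}$. Then
$$\kappa^\flat\in(-\sigma/a_p)^{1/p}+\varepsilon S .$$
By the chain rule, its rays and gains are those of Section 1. Extend it from that subinterval to a model symbol by interpolating $\partial_\sigma\kappa^\flat$ with $-1$, using a cutoff in $\sigma$. The subinterval is always chosen to contain all frequencies under consideration.

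For a symbol $\kappa(t,y,\sigma)$, define
$$m_0=1,\qquad m_{j+1}=m_j\#\kappa+hD_ym_j,\qquad \mathcal R(\kappa)=\sigma+\sum_j\varepsilon^{p-j}a_jm_j .$$
By induction, $\eta^j-m_j$ is a left $\#$-multiple of $\eta-\kappa$. Hence, with $\ell^P=\sum_j\varepsilon^{p-j}a_j\eta^j$,
$$\sigma+\ell^P=q^P\#(\eta-\kappa)+\mathcal R(\kappa), \tag{2.1}$$
where $q^P$ is polynomial in $\eta$.

**Lemma 2.1.** *For each compact $\Xi\subset(0,\infty)$ there is a model symbol $\kappa^P\in\kappa^\flat+hS$ with $\mathcal R(\kappa^P)\equiv0$ for $-\sigma\in\Xi$.*

*Proof.* Work near $-\sigma\in\Xi$. Replacing $\#$ by the ordinary product changes $\mathcal R(\kappa^\flat)$ by an element of $hS$. What remains is $\varepsilon^p$ times the error in (1.3). So $\mathcal R(\kappa^\flat)\in hS$.

If $r\in h\varepsilon^jS$, then
$$\mathcal R(\kappa+r)-\mathcal R(\kappa)-pa_p\kappa_0^{p-1}r\in h\varepsilon^{j+1}S .$$
Since $pa_p\kappa_0^{p-1}\ge c$, we can remove the error order by order. Sum the corrections by Borel's lemma and cut off in $\sigma$. ∎

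## 3. The evolution in the space variable

In Sections 3 and 4, operators act on $L^2(\mathbb R_t)$. Write $\rho=(t,\sigma)$, and let $\operatorname{Op}^w$ be the $h$-Weyl quantization. Let $S_0$ consist of the symbols with all $\rho$-derivatives uniformly bounded. They may depend continuously on $y$.

Define the coherent states and the associated isometry by
$$\varphi_\rho(t')=(\pi h)^{-1/4}e^{i\sigma(t'-t)/h-(t'-t)^2/2h},\qquad \mathcal Tu(\rho)=(2\pi h)^{-1/2}\langle u,\varphi_\rho\rangle .$$
Put $\Pi=\mathcal T\mathcal T^*$ and $z=|\rho-\rho'|/\sqrt h$. A **wave packet at $\rho_0$** is a family $\psi$ such that
$$\|\langle(\rho-\rho_0)/\sqrt h\rangle^n\mathcal T\psi\|=O_n(1)\quad\text{as }h\to0,\text{ for every }n.$$
Equivalently, $\psi$ is a coherent state whose Gaussian profile is replaced by a bounded family of Schwartz functions.

We use two standard facts [8, 13, 19].

**(F1)** The kernel of $\Pi$ has modulus $(2\pi h)^{-1}e^{-z^2/4}$. For $a\in S_0$, the kernel of $\mathcal T\operatorname{Op}^w(a)\mathcal T^*$ is $O(h^{-1}\langle z\rangle^{-\infty})$, and $\mathcal T^*a\mathcal T-\operatorname{Op}^w(a)\in h\operatorname{Op}^w(S_0)$.

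**(F2)** Let $\alpha\in-\sigma+S_0$ be real. Let $V(y,y')$ be the unitary propagator of $hD_yw=\operatorname{Op}^w(\alpha)w$, and let $\Phi_{y,y'}$ be the ray flow of $\alpha$. For bounded $|y-y'|$ and $a\in S_0$,
$$V(y',y)\operatorname{Op}^w(a)V(y,y')\in\operatorname{Op}^w(a\circ\Phi_{y,y'}+hS_0).$$
Moreover, $V(y,y')$ maps wave packets at $\rho$ to wave packets at $\Phi_{y,y'}(\rho)$. These are Egorov's theorem and the propagation of coherent states. Their proofs differentiate symbols only in $\rho$, so no bounds on $y$-derivatives are needed.

The next lemma is the central estimate. The symbol $g$ in it has no sign, and $\int|g|\,dy$ may be a negative power of $h$.

**Lemma 3.1.** *Fix $0<\delta<1$ and $A\ge1$. For $0\le y\le1$, let $g_y\in h^{\delta-1}S_0$ be real and let $r_y\in h^\delta S_0$. For $I=[y',y]$, let $W_I$ be the propagator from $y'$ to $y$ of*
$$\partial_yw=\operatorname{Op}^w(g_y+r_y)w,$$
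*and put $G_I=\int_Ig_y\,dy$. Suppose that $G_I(\rho)\le\Gamma$ for all $I$ and $\rho$, where $1\le\Gamma\le A\log(1/h)$. Then, for small $h$:*

*(i) $\|W_I\|\le2e^\Gamma$.*

*(ii) If $G_{[0,y]}(\rho_0)\ge-A$ for all $y$, then $e^{-G_{[0,y]}(\rho_0)}W_{[0,y]}\varphi_{\rho_0}$ is a wave packet at $\rho_0$ of norm $1+o(1)$, uniformly in $y$.*

*Proof.* Put $\mathsf N=h^{\delta-1}$ and $\vartheta=h^\delta\Gamma$. The function $\Gamma-G_I$ is nonnegative on $\mathbb R^2$ and has Hessian $O(\mathsf N|I|)$. Taylor's formula therefore gives
$$|\nabla G_I|^2\le C\mathsf N|I|\,(\Gamma-G_I). \tag{3.1}$$

*Step 1: weights.* Let $\phi_y=\max_{0\le y'\le y}G_{[y',y]}$. Then
$$0\le\phi_y\le\Gamma,\qquad \phi_y\ge\phi_{y'}+G_{[y',y]},\qquad|\phi_y-\phi_{y'}|\le C\mathsf N|y-y'| .$$
By (3.1), each $\max(G_I,0)$ has Lipschitz constant at most $C\sqrt{\mathsf N\Gamma}$. The same then holds for $\phi_y$. Thus $|\phi_y(\rho)-\phi_y(\rho')|\le\min(h^{\delta/3}z,\Gamma)$. Treating $z\le h^{-\delta/3}$ and $z>h^{-\delta/3}$ separately, we get
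$$e^{|\phi_y(\rho)-\phi_y(\rho')|}\le e\,\langle z\rangle^{3A/\delta}. \tag{3.2}$$

Fix $n_0\ge0$ and define
$$|F|_y=\|\langle(\rho-\rho_0)/\sqrt h\rangle^{n_0}e^{-\phi_y}F\|_{L^2(\mathbb R^2)},\qquad\|u\|_y=|\mathcal Tu|_y .$$
By (F1), (3.2) and Schur's test, $\Pi$ and $\operatorname{Op}^w(S_0)$ are uniformly bounded in these norms. In Steps 2 and 3, an operator attached to $I=[y',y]$ is measured from the norm at $y'$ to the norm at $y$. With this convention, multiplication by $e^{G_I}$ has norm at most one.

*Step 2: an almost multiplicative family.* Put $X=\phi_y-\phi_{y'}-G_I\ge0$. Then $\Gamma-G_I\le X+2\Gamma$, so (3.1) gives
$$e^{-\phi_y+\phi_{y'}}|\nabla e^{G_I}|\le C\sqrt{\mathsf N|I|}\;e^{-X}\sqrt{X+2\Gamma}\le C\sqrt{\mathsf N|I|\Gamma}.$$
The kernel of $[\Pi,e^{G_I}]$ is $\Pi(\rho,\rho')(e^{G_I(\rho')}-e^{G_I(\rho)})$. Integrate the last bound along the segment from $\rho$ to $\rho'$, and move the weights to the endpoints by (3.2). Schur's test gives
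$$\|[\Pi,e^{G_I}]\|\le C\sqrt{\vartheta|I|}. \tag{3.3}$$
Hence $B_I=\mathcal T^*e^{G_I}\mathcal T$ has norm at most $1+o(1)$.

If $I$ consists of $I_1$ followed by $I_2$, then
$$\mathcal T(B_I-B_{I_2}B_{I_1})=\Pi e^{G_{I_2}}(1-\Pi)e^{G_{I_1}}\mathcal T=[\Pi,e^{G_{I_2}}]\,[e^{G_{I_1}},\Pi]\,\mathcal T .$$
Therefore
$$\|B_I-B_{I_2}B_{I_1}\|\le C\vartheta|I|. \tag{3.4}$$

If $|I|\le h^2$, the norms at points of $I$ are uniformly equivalent. Expanding to first order and using (F1),
$$\|W_I-B_I\|\le C(h^\delta|I|+\mathsf N^2|I|^2)\le C\vartheta|I|. \tag{3.5}$$

*Step 3: dyadic refinement.* Suppose that $\|W_I\|\le3$ for all $I\subset[0,b]$, and fix such an $I$. Choose $n\simeq\log(1/h)$ with $2^{-n}\le h^2$.

For $0\le j\le n$, cut $I$ into $2^j$ equal parts. A *product of level $j$* is an ordered product of the operators $B_{I'}$ over consecutive parts $I'$. Products of level $n+1$ are those of level $n$ with $W_{I'}$ in place of $B_{I'}$. Let $M_j\ge1$ be the largest norm of a product of level $j$, the empty product included.

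Refine one factor at a time. By (3.4) and (3.5), a product of level $j$ differs from the corresponding product of level $j+1$ by at most $C\vartheta M_jM_{j+1}$. Consequently
$$M_j^{-1}\ge M_{j+1}^{-1}-C\vartheta .$$
Since $M_{n+1}\le3$ and $n\vartheta\to0$, every $M_j$ is at most $4$. Summing over the levels gives
$$\|W_I-B_I\|\le Cn\vartheta=o(1),\qquad\|W_I\|\le2. \tag{3.6}$$
By continuity in $b$, (3.6) holds for all $I\subset[0,1]$. Taking $n_0=0$ proves (i).

*Step 4: proof of (ii).* Let $I=[0,y]$, and now write $z=|\rho-\rho_0|/\sqrt h$. The hypothesis gives $\phi_y(\rho_0)\le G_I(\rho_0)+A$. By (3.2),
$$e^{-G_I(\rho_0)}\le C\langle z\rangle^{3A/\delta}e^{-\phi_y(\rho)} .$$
Since $\phi_0=0$ and $n_0$ is arbitrary, (3.6) gives the wave packet bounds. Together with (3.3), it also gives
$$e^{-G_I(\rho_0)}\mathcal TW_I\varphi_{\rho_0}=e^{G_I-G_I(\rho_0)}\mathcal T\varphi_{\rho_0}+o_{L^2}(1).$$
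By (3.1) and Taylor's formula, $|G_I(\rho)-G_I(\rho_0)|\le o(1)(z+z^2)$. As $|\mathcal T\varphi_{\rho_0}|^2=(2\pi h)^{-1}e^{-z^2/2}$, the norm tends to one. ∎

We apply the lemma as follows. Let $\kappa$ be a model symbol, and let $Z(y,y')$ be the propagator of $hD_yw=\operatorname{Op}(\kappa)w$. Write $\operatorname{Op}(\kappa)=\operatorname{Op}^w(\kappa^w)$, so that $\kappa^w\in\kappa+hS$. Let $V,\Phi$ be as in (F2) with $\alpha=\operatorname{Re}\kappa^w$. Then
$$Z(y,y')=V(y,0)W_{[y',y]}V(0,y'),\qquad g_y=-h^{-1}\operatorname{Im}\kappa^w\circ\Phi_{y,0}\in NS_0,\quad r_y\in\varepsilon S_0. \tag{3.7}$$
Here $G_I$ is exactly the gain of $\kappa^w$. Since $Nh=\varepsilon\le h^{1/p}$, we may take $\delta=1/(2p)$. This choice still works if each symbol estimate for $\operatorname{Im}\kappa^w$ loses a power of $\log\lambda$.

## 4. From fixed position to fixed time

Fix $s\in\mathbb R$ and put $\omega_d=\langle(t-s)/d\rangle^{-1}$.

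**Lemma 4.1.** *Let $\kappa$ be a model symbol with $\|Z(y,y')\|\le M$ for all $y\ge y'$. Then, for every $a$,*
$$\int_a^{a+1}\|\omega_{1/N}Z(y,a)w\|^2dy+\int_{a-1}^a\|\omega_{1/N}Z(a,y)^*w\|^2dy\le CM^CN^{-1}\|w\|^2 .$$

*Proof.* The reflection $(t,y)\mapsto(-t,-y)$ turns the adjoint equation into another model equation. So we need only treat the first integral. Let
$$1/N\le d\le d'\le\min(1,d/\varepsilon).$$

*The unitary evolution.* Use the calculus in the variable $(t-s)/d$, whose parameter is $h/d\le\varepsilon$. It gives
$$\frac ih\Big[\arctan\frac{t-s}d,\operatorname{Op}^w(\alpha)\Big]=\frac1d\,\omega_d\Big(\operatorname{Op}^w(-\partial_\sigma\alpha)+O(h/d)\Big)\omega_d\ge\frac cd\,\omega_d^2 .$$
Integrating along the evolution $V$, we obtain
$$\int_a^{a+1}\|\omega_dV(y,a)w\|^2dy\le Cd\|w\|^2. \tag{4.1}$$

Next put $X=(t-s)/d'+i$ and $w=Xw'$, so that $\|w'\|=\|\omega_{d'}w\|$. We have $|\omega_dX|\le\omega_d+d/d'$ and
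$$V(y,a)X=XV(y,a)+\frac1{d'}\int_a^yV(y,y')\,O(1)\,V(y',a)\,dy' .$$
By (4.1) and Minkowski's inequality,
$$\int_a^{a+d'}\|\omega_dV(y,a)w\|^2dy\le Cd\|\omega_{d'}w\|^2. \tag{4.2}$$

*Comparison with $Z$.* Fix $y\in[a,a+d']$. The operators $V(y,y_2)Z(y_2,y_1)V(y_1,y)$, for $a\le y_1\le y_2\le y$, form a propagator bounded by $M$. By (F2), its generator lies in $N\operatorname{Op}^w(S_0)$, so its commutator with $t$ is $O(Nh)=O(\varepsilon)$. Duhamel's formula shows that $W'=Z(y,a)V(a,y)$ satisfies
$$\|[t,W']\|\le CM^2\varepsilon d'\le CM^2d .$$
With $R=((t-s)/d+i)^{-1}$, we have $RW'=W'R-R[t/d,W']R$. Hence
$$\|\omega_dZ(y,a)w\|\le CM^2\|\omega_dV(y,a)w\| .$$
Combining this with (4.2),
$$\frac1d\int_a^{a+d'}\|\omega_dZ(y,a)w\|^2dy\le CM^4\|\omega_{d'}w\|^2. \tag{4.3}$$

*Iteration.* Put $\mathcal D(d)=d^{-1}\int_a^{a+1}\|\omega_dZ(y,a)w\|^2dy$. Apply (4.3) with initial point $y'$ and datum $Z(y',a)w$, and integrate with respect to $dy'/d'$ over $[a,a+1]$. Use (4.3) once more for the initial interval $[a,a+d']$. This gives
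$$\mathcal D(d)\le CM^4\big(\mathcal D(d')+\|w\|^2\big).$$
At most $p-1$ steps lead from $d=1/N$ to $d=1$, and $\mathcal D(1)\le M^2\|w\|^2$. ∎

## 5. The model Cauchy problem

**Lemma 5.1 (division).** *Let $\varpi\in\sigma+\eta+S$. Suppose that $\operatorname{Im}\varpi\in\varepsilon S$ and that $\partial_\sigma\operatorname{Re}\varpi,\ \partial_\eta\operatorname{Re}\varpi\ge c$. Let $\Sigma=\{\operatorname{Re}\varpi=0\}$, and let $v$ be one of the variables $\sigma,\eta$.*

*(i) Every $a\in S$ can be written $a\equiv\alpha\#\varpi+r$, with $\alpha,r\in S$, $r$ independent of $v$, and $r-a|_\Sigma\in\varepsilon S$.*

*(ii) If $\alpha,r\in S$, $r$ is independent of $v$, and $\alpha\#\varpi+r\equiv0$ on a subset of $\Sigma$, then $r\equiv0$ on that subset.*

*Proof.* The set $\Sigma$ is a graph over the variables other than $v$. Put $r_0=a|_\Sigma$ and $\alpha_0=(a-r_0)/\operatorname{Re}\varpi$. By Taylor's formula, $\alpha_0$ and $(\sigma+\eta)\alpha_0$ lie in $S$. Also $a-\alpha_0\#\varpi-r_0\in\varepsilon S$. Iterate, and apply Borel's lemma with the seminorms of both $\alpha$ and $(\sigma+\eta)\alpha$. This proves (i).

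For (ii), take derivatives in the variables $(t,Ny,\sigma,\eta)$. Suppose all derivatives of $\alpha$ and $r$ are $O(\varepsilon^j)$ on the subset. Then those of $\alpha\operatorname{Re}\varpi+r$ are $O(\varepsilon^{j+1})$ there. Using $\operatorname{Re}\varpi$ as a coordinate in place of $v$, we get the same bound for $r$ and then for $\alpha$. Conclude by induction. ∎

Let $\kappa$ be a model symbol. Write $\{\eta=\kappa_0\}$ as $\{\sigma=-\ell_0(t,y,\eta)\}$. Then $\ell_0-\eta\in S$ and $\partial_\eta\ell_0\ge c$. The quotient $q_0=(\sigma+\ell_0)/(\eta-\kappa_0)$ lies in $S$ and is bounded below.

Divide $\sigma+\ell_0-q_0\#(\eta-\kappa)\in\varepsilon S$ by $\eta-\kappa$, with $v=\sigma$. We obtain
$$\sigma+\ell\equiv q\#(\eta-\kappa),\qquad \ell=\ell(t,y,\eta)\in\ell_0+\varepsilon S,\quad q\in q_0+\varepsilon S. \tag{5.1}$$
If $\kappa=-\sigma$ for large $t$, then $\ell\equiv\eta$ there by (ii). A negligible modification makes $\ell=\eta$ for large $t$.

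Put $\mathcal L=h^{-1}\operatorname{Op}(\ell)$. This is a bounded perturbation of $D_y$, so $D_t+\mathcal L$ has a propagator $U(t,s)$ on $L^2(\mathbb R_y)$. Since $\mathcal L-\mathcal L^*=O(N)$,
$$\|U(t,s)\|\le e^{CN|t-s|}. \tag{5.2}$$

**Proposition 5.2.** *Assume (5.1), with $\ell=\eta$ for large $t$. Suppose the gains of $\kappa$ on intervals of length at most one are at most $\Gamma$, where $1\le\Gamma\le A\log\lambda$ and $A$ is fixed. Then, for large $\lambda$,*
$$\|U(t,s)\|\le e^{C\Gamma}\qquad(0\le t-s\le1).$$
*If $N=\lambda^{p-1}$ and $\nu>1/2$, solutions of $(D_t+\mathcal L)u=F$ on $[s,s+1]$ also satisfy*
$$\|u\|_{L^\infty_tL^2_y}+\|u\|_{L^\infty_yL^2_t}\le e^{C\Gamma}\big(\|u(s)\|+\|F\|_Y\big),\qquad\|F\|_Y=N^{-1/2}\|\langle Ny\rangle^\nu F\|_{L^2}. \tag{5.3}$$

*Proof.* Put $\mu=C_1\Gamma$, where $C_1$ is a large constant fixed below. In Steps 1–3 assume $N\ge\mu$, so that $\mu h\le\varepsilon$. For large $\lambda$ we also have $\mu\varepsilon\le1$.

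*Step 1: damping.* Let $q^{-1}$ be the $\#$-inverse of $q$. Divide with $v=\eta$:
$$q^{-1}\equiv\alpha\#(\sigma+\ell-i\mu h)+r,\qquad r\in-\partial_\sigma\kappa_0+\varepsilon S .$$
Set $\kappa_\mu=\kappa+i\mu hr$ and $q'=q^{-1}+i\mu h\alpha$. By (5.1),
$$\eta-\kappa_\mu\equiv q'\#(\sigma+\ell-i\mu h). \tag{5.4}$$
The symbol $\kappa_\mu$ is a model symbol, with bounds independent of $C_1$. Its Weyl symbol lies in $\kappa-i\mu h\,\partial_\sigma\kappa_0+hS$. By stability, the gains of this Weyl symbol are at most $\Gamma+C-c\mu|I|$ for $|I|\le1$.

Let $Z_\mu$ be the propagator for $\kappa_\mu$. Use (3.7), and apply Lemma 3.1(i) to $g+c\mu$. This gives
$$\|Z_\mu(y,y')\|\le2e^{\Gamma+C-c\mu(y-y')}\qquad(0\le y-y'\le1).$$
Choose $C_1$ so that the right side is at most $e^{-1}$ when $y-y'=1$. Then
$$\|Z_\mu(y,y')\|\le e^{C\Gamma}e^{-(y-y')}\qquad(y\ge y'). \tag{5.5}$$

*Step 2: space-time estimates.* Define $\mathcal EF(y)=i\int_{-\infty}^yZ_\mu(y,y')F(y')\,dy'$. Let $\omega$ be the weight $\omega_{1/N}$, centered at any time. Apply Lemma 4.1 on unit intervals, then (5.5) and the inequalities of Minkowski and Young. For $w=\mathcal EF$ we obtain
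$$\|w\|_{L^2}+\|w\|_{L^\infty_yL^2_t}+N^{1/2}\|\omega w\|_{L^2}\le e^{C\Gamma}\min\big(\|F\|_{L^2},\|F\|_{L^1_yL^2_t}\big). \tag{5.6}$$
The same estimate holds for $\mathcal E^*$. By duality,
$$\|w\|_{L^2}+\|w\|_{L^\infty_yL^2_t}\le e^{C\Gamma}N^{-1/2}\|\omega^{-1}F\|_{L^2}. \tag{5.7}$$

Now let $(D_t+\mathcal L)u=F$, where $F\in L^2$ is supported in $|t-s|\le1$ and $u=0$ for $t<s-1$. Because $\ell=\eta$ for large $t$, the function $w=e^{-\mu(t-s)}u$ belongs to $L^2(\mathbb R^2)$. By (5.5), the equation $hD_yw=\operatorname{Op}(\kappa_\mu)w$ has no nonzero solution in $L^2(\mathbb R^2)$. So (5.4) implies
$$w=\mathcal E\big(\operatorname{Op}(q')e^{-\mu(t-s)}F+Rw\big),\qquad R\equiv0 .$$
The operator $\operatorname{Op}(q')$ is bounded for each of the norms $\|F\|_{L^2}$, $\|F\|_Y$ and $\|\omega^{-1}F\|_{L^2}$. Also $\|F\|_{L^1_yL^2_t}\le C\|F\|_Y$. The term $Rw$ can be absorbed, since $e^{C\Gamma}$ is at most a power of $\lambda$.

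Thus (5.6) and (5.7) hold for $u$ restricted to $|t-s|\le2$, with $Y$ in place of $L^1_yL^2_t$.

*Step 3: initial and final values.* Let $u=U(\cdot,s)u_0$. Multiply $u$ by a cutoff that rises from $0$ to $1$ on $[s-1/N,s]$. By (5.2), the resulting source satisfies $N^{-1/2}\|\omega^{-1}F\|_{L^2}\le C\|u_0\|$, with $\omega$ centered at $s$. By (5.7), on $[s,s+1]$,
$$\|U(\cdot,s)u_0\|_{L^2}+\|U(\cdot,s)u_0\|_{L^\infty_yL^2_t}\le e^{C\Gamma}\|u_0\|. \tag{5.8}$$

Next let $u$ have source $F$ and $u(s)=0$, and fix $t\in[s,s+1]$. To estimate $u(t)$, we may set $F=0$ outside $[s,t]$. By (5.2) and (5.6),
$$\|u(t)\|\le CN^{1/2}\|u\|_{L^2([t,t+1/N]\times\mathbb R)}\le e^{C\Gamma}\min(\|F\|_{L^2},\|F\|_Y). \tag{5.9}$$
The function $(t-s)U(t,s)u_0$ has zero datum and source $-iU(t,s)u_0$. Therefore (5.8) and (5.9) give $\|U(s+1,s)\|\le e^{C\Gamma}$.

*Step 4: shorter times.* Let $T=t-s\le1$. If $NT\le\mu$, use (5.2). Otherwise substitute $(s+Tt,Ty)$ for $(t,y)$. This replaces $(N,h)$ by $(NT,h/T)$ and preserves all hypotheses and symbol bounds. Step 3 then gives $\|U(s+T,s)\|\le e^{C\Gamma}$.

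Estimate (5.3) follows from this bound together with (5.6), (5.8) and (5.9). ∎

We also need to know that the model evolution preserves frequency localization.

**Lemma 5.3.** *Assume (5.1), and let $\Xi_0\subset\operatorname{int}\Xi_1$ be compact intervals. There are $\delta_0>0$, independent of $\lambda$, and $b(t,y,\eta)\in S$ such that, for $|t|\le\delta_0$,*
$$|b|\ge\tfrac12\ \text{ where }\ell_0\in\Xi_0,\qquad b\equiv0\ \text{ where }\ell_0\notin\Xi_1,\qquad[\sigma+\ell,b]_\#\equiv0 .$$

*Proof.* Let $X=\partial_y-\partial_\sigma\kappa_0\,\partial_t+\partial_t\kappa_0\,\partial_\sigma$. For $\beta(t,y,\sigma)\in S$,
$$\tfrac ih[\eta-\kappa,\beta]_\#-X\beta\in\varepsilon S .$$
We can therefore solve $[\eta-\kappa,\beta]_\#\equiv0$ on bounded $y$-intervals, order by order, by integrating along rays. The solution is supported on the rays issuing from the support of its initial value.

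Fix a large $C_2$. Choose a smooth $\beta_*(t,\sigma)\ge0$ that equals one where $|t|+\operatorname{dist}(-\sigma,\Xi_0)\le C_2\delta_0$ and vanishes where this quantity exceeds $2C_2\delta_0$. For $j\in\mathbb Z$, let $\beta_j$ be the solution equal to $\beta_*$ at $y=j\delta_0$.

Along rays, $dt/dy\simeq1$ and $|d\sigma/dy|\le C$. So in the strip $|t|\le2\delta_0$, the symbol $\beta_j$ is supported where
$$|y-j\delta_0|+\operatorname{dist}(-\sigma,\Xi_0)\le C\delta_0 .$$
Sum the $\beta_j$ and cut off in $t$ to obtain $\beta\in S$. For $|t|\le\delta_0$, we have $[\eta-\kappa,\beta]_\#\equiv0$, and $\operatorname{Re}\beta\ge1-O(\varepsilon)$ near $-\sigma\in\Xi_0$. If $\delta_0$ is small, $\beta$ vanishes unless $-\sigma$ lies in a fixed compact subset of $\operatorname{int}\Xi_1$.

Divide $\beta\equiv\alpha\#(\sigma+\ell)+b$, with $v=\sigma$. Lemma 5.1 gives the first two properties of $b$. For $|t|\le\delta_0$, (5.1) gives
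$$[\sigma+\ell,b]_\#\equiv\big([q,\beta]_\#\,\#\,q^{-1}-[\sigma+\ell,\alpha]_\#\big)\#(\sigma+\ell).$$
The left side is independent of $\sigma$, so it is negligible by Lemma 5.1(ii). ∎

## 6. Sufficiency and smoothing

Put $\Lambda=1$ in case (a) of Theorem 1 and $\Lambda=\log\lambda$ in case (b). Assume the corresponding bound on the gains.

We solve the Cauchy problem near an arbitrary time in $\mathcal I$, which we take to be $0$. The estimates will hold at every Sobolev index, so finitely many such neighborhoods can be joined to cover any compact $J$. Take $N=\lambda^{p-1}$. Then $h=\varepsilon^p$, and time is not rescaled.

### Choice of the model

Let $\chi\in C_c^\infty((1/2,2))$ generate a dyadic partition of unity. Make the following choices, in order, with all intervals compact in $(0,\infty)$.

- $\Xi_0$ is a neighborhood of the closure of the values of $a_p\eta^p$ for $1/3\le\eta\le3$.
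- $\Xi_1$ is a neighborhood of $\Xi_0$.
- $\tilde\chi\in C_c^\infty(0,\infty)$ equals one near the closure of the set of $\eta>0$ for which $a_p\eta^p$ takes a value in $\Xi_1$.
- $\Xi\supset\Xi_1$ is a neighborhood of the closure of the values of $a_p\eta^p$ for $\eta\in\operatorname{supp}\tilde\chi$.

Let $J_0\subset\mathcal I$ be a compact neighborhood of $0$. Choose $\psi\in C_c^\infty(\mathcal I\times(-\infty,0))$ equal to one near $J_0\times(-\Xi)$. Choose $\tilde\psi(t)\in C_c^\infty$ equal to one near the time projection of $\operatorname{supp}\psi$. Both cutoffs take values in $[0,1]$. With $\kappa^P$ from Lemma 2.1, define
$$\kappa=-\sigma+\tilde\psi\,(\operatorname{Re}\kappa^\flat+\sigma)+i\psi\operatorname{Im}\kappa^\flat+\psi\,(\kappa^P-\kappa^\flat).$$
This is a model symbol. It equals $\kappa^P$ where $\psi=1$, and it equals $-\sigma$ for large $|t|$.

Its gains on unit intervals are at most $C\Lambda$. To see this, drop the last term, which is allowed by stability. Along a ray, write $\psi=\int_0^1\mathbf 1_{\{\psi>v\}}\,dv$. Each component of $\{\psi>v\}$ is a ray segment of $P$ with frequency $\simeq\lambda$, over a fixed compact part of $\mathcal I$. Its gain is therefore at most $C\Lambda$. The number of components, integrated in $v$, is at most $1+\int|d\psi/dy|\,dy\le C$.

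So Proposition 5.2 applies with $\Gamma=C\Lambda$.

### The parametrix

By (2.1) and (5.1),
$$\ell^P-\ell\equiv(q^P-q)\#(\eta-\kappa)$$
for $t\in J_0$, $-\sigma\in\Xi$ and bounded $\eta$. By Lemma 5.1(ii), $\ell\equiv\ell^P$ for $t\in J_0$ and $\eta\in\operatorname{supp}\tilde\chi$.

Write $\chi_\lambda=\chi(D_x/\lambda)$ and $\tilde\chi_\lambda=\tilde\chi(D_x/\lambda)$. Let $B(t)=\operatorname{Op}(b)$ be given by Lemma 5.3, with $\delta_0\le1/2$ and $[-\delta_0,\delta_0]\subset J_0$. From now on, $-\delta_0\le s\le t\le\delta_0$.

Since $U$ is polynomially bounded in $\lambda$, Duhamel's formula gives $U(t,s)B(s)\equiv B(t)U(t,s)$. By ellipticity, $\chi_\lambda\equiv B(s)A_1\equiv A_2B(t)$ for uniformly bounded operators $A_1,A_2$. Since $b\equiv0$ on $\operatorname{supp}\tilde\chi'$,
$$(L\tilde\chi_\lambda-\tilde\chi_\lambda\mathcal L)B\equiv0,\qquad B(\tilde\chi_\lambda L-\mathcal L\tilde\chi_\lambda)\equiv0 .$$
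It follows that
$$(L\tilde\chi_\lambda-\tilde\chi_\lambda\mathcal L)(t)\,U(t,s)\chi_\lambda\equiv0,\qquad\chi_\lambda U(t,s)\,(\tilde\chi_\lambda L-\mathcal L\tilde\chi_\lambda)(s)\equiv0. \tag{6.1}$$
For each $m$, these two operators are polynomially bounded from $H^{-m}$ to $H^m$. By interpolation, they are $O(\lambda^{-\infty})$ between any two Sobolev spaces.

Carry out this construction for all large dyadic $\lambda$ and for both signs of the frequency. Let $\chi_{\rm low}$ be the remaining low-frequency multiplier, and set
$$E(t,s)=\chi_{\rm low}+\sum\tilde\chi_\lambda U_\lambda(t,s)\chi_\lambda,\qquad E'(t,s)=\chi_{\rm low}+\sum\chi_\lambda U_\lambda(t,s)\tilde\chi_\lambda .$$
Both operators equal the identity at $t=s$. By almost orthogonality, they map $H^{m+m_*}$ to $H^m$ for every $m$, strongly continuously in $(t,s)$. Here $m_*$ is finite, and $m_*=0$ in case (a). By (6.1), $R(t,s)=PE(t,s)$ is uniformly smoothing.

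**Existence.** Put
$$u(t)=E(t,s)u_0+i\int_s^tE(t,r)(f+f')(r)\,dr. \tag{6.2}$$
The equation $Pu=f$ becomes
$$f'(t)+i\int_s^tR(t,r)f'(r)\,dr=-R(t,s)u_0-i\int_s^tR(t,r)f(r)\,dr .$$
Iteration solves this Volterra equation. Every norm $\|f'\|_{L^\infty H^{m'}}$ is bounded by $C(\|u_0\|_{H^m}+\|f\|_{L^1H^m})$, for any $m$. This gives a solution with loss $m_*$.

**Uniqueness.** Let $u\in C([s,t];H^m)$ satisfy $Pu=0$ and $u(s)=0$. Differentiate $E'(t,r)u(r)$ in $r$. By (6.1), $u(t)=\int_s^tR'(t,r)u(r)\,dr$ with $R'$ uniformly smoothing. Gronwall's inequality gives $u=0$.

This proves sufficiency in Theorem 1.

### Smoothing

Assume the gain bound in case (a). Let $u_\lambda$ be the contribution of one dyadic term to (6.2), with $f=f_1+f_2$. Return to $x=Ny$ in (5.3), and use Minkowski's inequality for the sources $f_1$ and $f'$. This gives
$$\|u_\lambda\|_{L^\infty_tL^2_x}+N^{1/2}\|u_\lambda\|_{L^\infty_xL^2_t}\le CM_\lambda,$$
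where
$$M_\lambda=\|\chi_\lambda u_0\|_{L^2}+\|\chi_\lambda(f_1+f')\|_{L^1L^2}+N^{-1/2}\|\langle x\rangle^\nu\chi_\lambda f_2\|_{L^2}.$$
Since $2\nu>1$, we get $N\|\langle x\rangle^{-\nu}u_\lambda\|_{L^2}^2\le CM_\lambda^2$. Splitting the $x$-integral at $|x|=N$ gives
$$\|\langle x\rangle^{-\theta/2}u_\lambda\|_{L^2}^2\le CN^{1-\theta}\|u_\lambda\|_{L^\infty_xL^2_t}^2+N^{-\theta}\|u_\lambda\|_{L^2}^2\le CN^{-\theta}M_\lambda^2 .$$
Multiply the squared estimates by $\lambda^{2m}$ and sum, using the Littlewood–Paley characterization of polynomially weighted Sobolev spaces. Since $N=\lambda^{p-1}$, this is the estimate in Theorem 2. Continuity in time follows by density.

Theorem 2 is therefore proved once we know that the gain bound is necessary.

## 7. Necessity

Assume (1.2), with $m_*=0$ in case (a). For $\theta\ge0$, consider the following statement.

**$(\mathrm R_\theta)$** For each compact $J\subset\mathcal I$, ray segments over $J$ with frequency $\lambda$ and spatial length at most $\lambda^\theta$ have gain at most $C_J\Lambda$.

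By subdivision, $(\mathrm R_\theta)$ extends to lengths $O(\lambda^\theta)$. Thus $(\mathrm R_{p-1})$ is the desired conclusion. Statement $(\mathrm R_0)$ holds because $\operatorname{Im}k$ is bounded. We show that $(\mathrm R_\theta)$ implies $(\mathrm R_{\theta+1/4})$ when $\theta+1/4\le p-1$.

Suppose that $(\mathrm R_{\theta+1/4})$ fails over $J$. Fix a compact interval $J'\subset\mathcal I$ containing $J$ in its interior, and a large constant $A$. There are segments over $J$, with arbitrarily large frequency $\lambda$ and length at most $\lambda^{\theta+1/4}$, whose gain is at least
$$\Gamma=A\Lambda .$$
We may assume $\zeta>0$.

*Step 1: selecting a segment.* Let $I$ be the spatial interval of such a segment. Label nearby rays by the value $\rho=(t,-(\zeta/\lambda)^p)$ at a fixed point of $I$. Over spatial distances at most $\lambda^{p-1}$, the ray flow is uniformly bi-Lipschitz in these coordinates. Put $r=(\log\lambda)^{-2}$.

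Start with $G_I(\rho)\ge\Gamma$. Suppose there are $I'\subset I$ and $\rho'$ with $|\rho'-\rho|\le r$ and $G_{I'}(\rho')>2\Gamma$. Then replace $\rho$ by $\rho'$, and replace $I$ by a half of $I'$ with gain at least $\Gamma$. Repeat as long as possible.

Every interval obtained has length at least $\Gamma/C\ge1$. So the procedure stops after $O(\log\lambda)$ steps, and the label moves by $o(1)$ in total. All rays involved stay over $J'$ and have frequency $\simeq\lambda$.

Finally, replace $I$ by a shortest subinterval with gain at least $\Gamma$ on the selected ray. We now have:

- $G_I(\rho)=\Gamma$;
- every initial subinterval of $I$ has gain between $0$ and $\Gamma$ on this ray;
- $G_{I'}(\rho')\le2\Gamma$ whenever $I'\subset I$ and $|\rho'-\rho|\le r$.

*Step 2: an amplified approximate solution.* Rescale as in Section 2 with $N=|I|$, so that $I$ becomes $[0,1]$. Let $\rho_0$ be the initial point of the selected ray. Take $\kappa^P$ from Lemma 2.1, with $\Xi$ large. Let $\kappa^w$ be its Weyl symbol and $\Phi$ the ray flow of $\kappa^w$. Write $\rho(y)=(t(y),\sigma(y))=\Phi_{y,0}(\rho_0)$.

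Choose $0\le\psi\le1$, equal to one on $B(\rho_0,cr/2)$ and supported in $B(\rho_0,cr)$, with $\partial^\alpha\psi=O(r^{-|\alpha|})$. Here $c$ is small. Let $w$ solve
$$hD_yw=\operatorname{Op}^w\big(\operatorname{Re}\kappa^w+i(\psi\circ\Phi_{0,y})\operatorname{Im}\kappa^w\big)w,\qquad w(0)=\varphi_{\rho_0}.$$
The cutoff is constant along rays. By Step 1 and stability, the gains of this symbol are at most $2\Gamma+C$ everywhere. Let $G(y)$ be the gain over $[0,y]$ on the central ray. Then $-C\le G(y)\le\Gamma+C$ and $G(1)\ge\Gamma-C$.

The cutoff costs only powers of $\log\lambda$. By (3.7), Lemma 3.1(ii) and (F2),
$$e^{-G(y)}w(y)\ \text{ is a wave packet at }\rho(y)\text{ of norm }1+o(1). \tag{7.1}$$

Write the equation for $w$ as $hD_yw=\operatorname{Op}(\kappa')w$. With the $m_j$ formed from $\kappa'$,
$$(hD_y)^jw=\operatorname{Op}(m_j)w,\qquad\varepsilon^pPw=\operatorname{Op}(\mathcal R(\kappa'))w .$$
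Within distance $c'r$ of $\rho(y)$ we have $\kappa'\equiv\kappa^P$, and hence $\mathcal R(\kappa')\equiv0$. Also, $e^{G(y)}$ is polynomially bounded in $\lambda$. So (7.1) has three consequences:

- $Pw$ and all its $y$-derivatives are $O(\varepsilon^\infty)$ in $L^2_t$;
- $\|(hD_y)^jw(y)\|\le C_{j,A}e^{G(y)}$;
- $w$ and its derivatives are negligible where $|t-t(y)|\ge cd$, with $d=\varepsilon^{1/4}$.

The last statement uses $d/\sqrt h\ge\varepsilon^{-1/4}$.

*Step 3: the contradiction.* A $y$-interval of length $4d$ has spatial length $4dN\le4\lambda^\theta$. By $(\mathrm R_\theta)$ over $J'$ and stability, there is $C_0$, independent of $A$, such that
$$G(y)\le C_0\Lambda\ \text{ on }[0,4d],\qquad G(y)\ge\Gamma-C_0\Lambda\ \text{ on }[1-4d,1].$$

Let $u$ be $w$ multiplied by a cutoff in $y$ at scale $d$, supported in $(0,1)$ and equal to one on $[d,1-d]$. Since $t'(y)\simeq1$, $Pu$ is negligible in $L^2_tH^{m_*}_x$ on the time interval $[t(2d),t(1-2d)]$.

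The intervals $T_1=[t(2d),t(3d)]$ and $T_2=[t(1-5d),t(1-2d)]$ have length $\simeq d$. Up to negligible errors,
$$\int_{T_1}\|(hD_y)^ju(t)\|_{L^2_y}^2dt\le\int_0^{4d}\|(hD_y)^ju(y)\|_{L^2_t}^2dy,\qquad \int_{T_2}\|u(t)\|_{L^2_y}^2dt\ge\int_{1-4d}^{1-3d}\|w(y)\|_{L^2_t}^2dy .$$
Square (1.2) and average over $t_1\in T_1$ and $t_2\in T_2$. Recall that $D_x=\lambda hD_y$.

In case (a), (7.1) gives $e^{\Gamma-C_0}\le Ce^{C_0}$, with $C$ independent of $A$. In case (b), it gives $e^{\Gamma-C_0\Lambda}\le C_A\lambda^{m_*}e^{C_0\Lambda}$. Either inequality is false if we first choose $A$ large and then let $\lambda\to\infty$.

This completes the proofs of Theorems 1 and 2. ∎

### Proof of Corollary 3

For time-independent coefficients, $\zeta$ is constant on rays. The substitution $u\mapsto\overline{u(-t,-x)}$ reverses time and replaces $k(x,\zeta)$ by $\overline{k(-x,\zeta)}$. It therefore reverses the sign of the gains. By Theorem 1, well-posedness in both directions is equivalent to
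$$\Big|\sum_{j=0}^{p-2}\zeta^{-j}\int_x^{x'}\operatorname{Im}k_j\Big|\le C\Lambda(|\zeta|)\qquad\text{for }|\zeta|\ge\zeta_0,\ \ |x-x'|\le|\zeta|^{p-1}.$$
The conditions of the corollary imply this term by term. Conversely, put $\lambda=\zeta_0+|x-x'|^{1/(p-1)}$, take $\zeta=\lambda,2\lambda,\dots,(p-1)\lambda$, and invert the Vandermonde matrix. This gives $\lambda^{-j}|\int_x^{x'}\operatorname{Im}k_j|\le C\Lambda(\lambda)$. ∎

## 8. Proof of Theorem 4

This section is independent of the preceding ones. We couple one wave resonantly to $n$ others. The wave feels all $n$ couplings, whereas a straight line resonates with at most one.

Let $n$ be a large integer. Put $\mu=n^{1/4}$ and $\lambda=\exp(n^{1/8})$, so that $\mu=(\log\lambda)^2$. On the torus $\mathbb T^2\ni(s,z)$, with normalized measure, define
$$e_j=e^{i(jz-j^2s)},\qquad f=n^{-1/2}\sum_{j=1}^ne_j,\qquad Q=\mu(f+\bar f),\qquad\mathcal H=n^2(D_s+D_z^2).$$
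For $x\in\mathbb R^d$, set
$$X=\frac x{2\lambda},\qquad s=n^2X_1,\qquad z=nx_2. \tag{8.1}$$
Fix a real $\chi\in C_c^\infty(\mathbb R^d)$ equal to one on $|X|\le4$, and let
$$b_n(x)=\lambda^{-1}\chi(X)Q(s,z).$$
Every derivative of $b_n$ tends to zero uniformly as $n\to\infty$.

*Step 1: the line integrals.* Segments on which $x_1$ is constant contribute zero. On any other segment, $z=z_0+vn^2X_1$ for some $v\in\mathbb R$. So $e_j$ is a unimodular constant times $\exp(in^2j(v-j)X_1)$. The function $\chi$ has uniformly bounded variation on lines. Hence
$$\Big|\int_\gamma\chi e_j\,dX_1\Big|\le C\min\Big(1,\frac1{n^2j|v-j|}\Big).$$
At most one $j$ has $|v-j|<1/2$. Therefore
$$\Big|\int_\gamma b_n\,dx_1\Big|\le C\mu n^{-1/2}=Cn^{-1/4}.$$
Let $b$ be a sum of translates of the $b_n$, for $n=2^l$ and $l\ge l_0$, with disjoint supports tending to infinity. For large $l_0$, it has the regularity, decay and integral bound stated in the theorem.

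*Step 2: growth on the torus.* Let $\Pi$ denote averaging in $z$, and put $Q_0=\mu(f\Pi+\Pi\bar f)$. Since $\Pi(f)=0$ and $\Pi(|f|^2)=1$, multiplication by $f$ maps the range of $\Pi$ isometrically into its orthogonal complement. So $Q_0$ is self-adjoint with norm $\mu$. For $\psi=1+f$,
$$Q_0\psi=\mu\psi,\qquad\mathcal H\psi=0 .$$

We have $[\mathcal H,e_j]=2n^2j\,e_jD_z$. Define
$$B_0=\mu n^{-1/2}\sum_{j=1}^n\frac{e_j}{2n^2j}\,D_z^{-1}(1-\Pi),\qquad B=B_0-B_0^* .$$
Then $[\mathcal H,B]=Q-Q_0$ and $\|B\|\le\mu n^{-3/2}$. Hence
$$(\mathcal H+iQ)(1-iB)=(1-iB)(\mathcal H+iQ_0)+QB-BQ_0 .$$
Since $\|Q\|\le2\mu n^{1/2}$, we have $\|QB-BQ_0\|\le3n^{-1/2}$. Also $\|e^{-it(\mathcal H+iQ_0)}\|\le e^{\mu t}$. By Duhamel's formula, $T(t)=e^{-it(\mathcal H+iQ)}$ satisfies
$$\|T(t)\|\le2e^{\mu t},\qquad T(t)\psi=e^{\mu t}\big(\psi+o_{L^2}(1)\big)\qquad(0\le t\le1). \tag{8.2}$$
Derivatives in $s$ and $z$ commute with $\mathcal H$, and the derivatives of $Q$ are bounded by powers of $n$. Differentiating the equation and using (8.2) inductively, we get
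$$\|T(t)\|_{H^m\to H^m}\le C_mn^{C_m}e^{\mu t}. \tag{8.3}$$

*Step 3: approximate solutions on $\mathbb R^d$.* Translate so that the piece $b_n$ of $b$ is centered at the origin. Consider
$$u(t,x)=e^{i\lambda x_1-i\lambda^2t}\,U(t,X,s,z),$$
with the substitution (8.1). Where $\chi=1$, the operator $P$ acts on $U$ as
$$\mathcal D+\lambda^{-1}\mathcal R,\qquad\mathcal D=D_t+D_{X_1}+\mathcal H+iQ .$$
Here $\mathcal R$ is a second-order differential operator in $(X,s,z)$. Each derivative of its coefficients is bounded by a power of $n$.

Let $\mathbf e=(1,0,\dots,0)$. Choose $a\in C_c^\infty(\{|X|<2\})$ equal to one on $|X|\le1$. Define
$$U_0=a(X-t\mathbf e)\,T(t)\psi,\qquad\mathcal DU_{j+1}=-\mathcal RU_j,\quad U_{j+1}|_{t=0}=0 .$$
For $0\le t\le1$, each $U_j$ is supported in $|X-t\mathbf e|\le2$, where $\chi=1$. By (8.3) and Sobolev embedding,
$$\|U_j(t)\|_{C^m}\le C_{jm}n^{C_{jm}}e^{\mu t}.$$

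Given $m_*$, take $U=\sum_{j=0}^{m_*+1}\lambda^{-j}U_j$. Then
$$(\mathcal D+\lambda^{-1}\mathcal R)U=\lambda^{-m_*-2}\mathcal RU_{m_*+1}.$$
Every power of $n$ is $o(\lambda)$. So, for large $n$,
$$\|u(0)\|_{H^{m_*}}\le\lambda^{d/2+m_*+1},\qquad\|Pu(t)\|_{H^{m_*}}\le\lambda^{d/2-1}e^{\mu t}.$$
The region $|X-t\mathbf e|\le1$ contains a box of volume $\simeq\lambda^d$ made of whole period cells. By (8.2),
$$\|u(t)\|_{L^2}\ge c\lambda^{d/2}e^{\mu t}.$$

If (1.2) held on $[0,t]$ for some $0<t\le1$, we would obtain
$$c\,e^{\mu t}\le C\lambda^{m_*+1}+C\lambda^{-1}e^{\mu t}.$$
Since $\mu=(\log\lambda)^2$, this fails for large $n$. As $P$ is independent of $t$, the same holds on every time interval. ∎
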